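\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Exponential metrics on Riemannian manifolds:\\ existence, conformal covariance and rigidity}
\author{Claude}
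\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For log-correlated Gaussian fields in dimension $d\ge3$, exponential metrics were constructed on flat space, as subsequential limits, by Ding--Gwynne--Zhuang and Contreras Hip--Zhuang. We construct the exponential metric $D^g_h$ on an arbitrary closed Riemannian manifold $(M,g)$, for every $\gamma\in(0,\sqrt{2d})$, as the limit in probability of Liouville first passage percolation. It obeys the conformal rule $D^{e^{2\varphi}g}_{h-Q\varphi}=D^g_h$. We also prove the converse: almost surely, every isometry between open subsets of two such spaces is a smooth conformal diffeomorphism which carries one field to the other. The fractal metric space therefore determines the smooth structure of $M$, the conformal class of $g$, and the field.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

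\section{Introduction}

\subsection{Liouville first passage percolation on manifolds}

\textit{Liouville quantum gravity} (LQG) is the geometry obtained by multiplying a Riemannian metric $g$ by the exponential of a log-correlated Gaussian field $h$. In two dimensions its distance function is the limit of \textit{Liouville first passage percolation} (LFPP) \cite{DDDF,DFGPS,GM,DGu}. This limit is conformally covariant \cite{GMc,Dev}, and it determines the conformal structure and the field \cite{MS,GMS,AFS}. In higher even dimensions, the volume measure and the Liouville action have been constructed on spheres and on more general manifolds \cite{Cer,DHKS}. The distance function has been studied on $\R^d$. There LFPP is tight \cite{DGZ}, and its subsequential limits satisfy a list of axioms \cite{CZ}.

On a surface a curved background causes no difficulty, because of isothermal coordinates. For $d\ge3$ a generic $g$ is not locally conformally flat. No chart then turns the covariance of $h$ into $-\log|x-y|$ plus a continuous function. So the flat theory cannot be transferred by absolute continuity or Weyl scaling, and even tightness needs a new proof. In this paper we construct the metric on every closed manifold and determine which of the resulting spaces are isometric.

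Fix $d\ge2$ and $\gamma\in(0,\sqrt{2d})$. As in \cite{CZ}, let $Q=d/\gamma+\gamma/2>\sqrt{2d}$ and $\xi=\gamma/\mathsf d_\gamma$, where $\mathsf d_\gamma$ is the Hausdorff dimension of the flat metric. Manifolds are smooth, closed, connected and $d$-dimensional.

\begin{definition}\label{def:field}
A \textit{log-correlated field on $(M,g)$} is a random generalized function $h_0+f$ of the following form. The field $h_0$ is centered Gaussian, and its covariance operator is a classical pseudodifferential operator of order $-d$ with principal symbol $c_d|k|_g^{-d}$, where $c_d=2^{d-1}\pi^{d/2}\Gamma(d/2)$. The function $f$ is random and continuous, and is coupled with $h_0$ in any way.
\end{definition}

The constant $c_d$ makes the covariance of $h_0$ equal to $-\log d_g(x,y)+O(1)$. The class of such fields depends only on the conformal class of $g$. It contains the field with covariance $c_d(1-\Delta_g)^{-d/2}$ and the co-polyharmonic fields of \cite{DHKS}.

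Let $\mathsf K\ge0$ be such that $x\mapsto\mathsf K(|x|)$ is a nonzero smooth function supported in the unit ball of $\R^d$. Let $h_\e(x)$ be the average of $h$ against the probability measure proportional to $\mathsf K(d_g(x,y)/\e)\,\mathrm{vol}_g(dy)$. LFPP on $M$ is the metric
\[
\mathcal L^{\e,g}_h(x,y):=\inf_{P:x\to y}\int_0^1e^{\xi h_\e(P(t))}|P'(t)|_g\,dt ,
\]
where the infimum is over piecewise $C^1$ paths.

\subsection{Main results}

Our first result constructs the metric.

\begin{theorem}[Existence and conformal covariance]\label{thm:exist}
There is a constant $\mathsf a=\mathsf a(d,\gamma,\mathsf K)\in(0,\infty)$ with the following property. For every $(M,g)$ and every log-correlated field $h$ on it, $\mathsf a^{-1}\e^{\xi Q-1}\mathcal L^{\e,g}_h$ converges in probability as $\e\to0$, uniformly on $M\times M$. The limit $D^g_h$ does not depend on $\mathsf K$. Moreover:
\begin{enumerate}
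\item Almost surely, $D_h^g$ is a length metric which is bi-H\"older equivalent to $d_g$.
\item The internal metric on a deterministic open set $U$ is determined by $h|_U$. Almost surely, $D^g_{h+f}=e^{\xi f}\cdot D^g_h$ for all continuous $f$.
\item For every smooth $\varphi:M\to\R$, almost surely $D^{e^{2\varphi}g}_{h-Q\varphi}=D^g_h$.
\end{enumerate}
\end{theorem}

The second result says that conformal changes are the only source of isometries.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $h$ and $h'$ be log-correlated fields on $(M,g)$ and $(M',g')$, coupled in any way. Almost surely, the following holds. Every distance-preserving bijection $\Phi$ from an open subset $U$ of $(M,D^g_h)$ onto an open subset of $(M',D^{g'}_{h'})$ is a $C^\infty$ conformal diffeomorphism, and
\[
h=h'\circ\Phi+Q\log|d\Phi|\qquad\text{on }U .
\]
\end{theorem}

\begin{cor}\label{cor:determine}
The isometry class of $(M,D^g_h)$ almost surely determines $h$ up to the coordinate change in Theorem~\ref{thm:rigid}. If $(M,g)$ and $(M',g')$ are not conformally diffeomorphic, then the laws of the isometry classes of $(M,D^g_h)$ and $(M',D^{g'}_{h'})$ are mutually singular.
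\end{cor}

For example, a single sample of the metric space distinguishes an exotic $7$-sphere from the standard one, although the two are homeomorphic. To our knowledge, Theorem~\ref{thm:rigid} is new for $d\ge3$ even in the flat case. The two-dimensional proof in \cite{GMS,AFS} rests on the conformal invariance of Brownian motion, which fails for $d\ge3$. See \cite{MT} for a related rigidity theorem for the Brownian sphere.

The construction needs a flat metric that is covariant under rotations and dilations. We obtain it from the following statement, whose uniqueness assertion is conjectured in \cite{CZ}. It serves here as an input to the two theorems above.

\begin{theorem}\label{thm:flat}
Let $D$ be a weak $\gamma$-exponential metric on $\R^d$ (Section~\ref{sec:weak}), and let $h$ be a whole-space log-correlated Gaussian field. There is $\mathsf a\in(0,\infty)$ such that $\mathsf a^{-1}\e^{\xi Q-1}\mathcal L^\e_h\to D_h$ in probability, locally uniformly. Consequently $D$ is unique up to a constant factor. For each similarity $T$ of ratio $r$, almost surely $D_h(T\cdot,T\cdot)=D_{h\circ T+Q\log r}$.
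\end{theorem}

\subsection{Proof strategy}

We embed $M$ in $\R^N$ and realize $h$ as the restriction of a log-correlated field on $\R^N$. The restriction of the same field to the tangent plane at $z$ is a flat field, so it defines a \textit{tangent metric} $D_z$. We show that LFPP on $M$ is close to $D_z$ in small balls about $z$, uniformly in $\e$. There are three main obstacles.

First, in a ball of radius $r$ the tangent plane follows $M$ only to precision $r^2$. The plane must therefore be changed about $\log\log\e^{-1}$ times between scale $\e$ and scale $1$, and the errors must be summable. Lemma~\ref{lem:planes} gives a polynomial bound for each change. It uses the Efron--Stein inequality, in the spirit of \cite{DDDF,GMl}.

Second, each comparison fails in a positive proportion of small balls, which a geodesic might prefer. Proposition~\ref{prop:reroute} shows that rare defects can be avoided, or crossed for free, while lengths change by a factor close to one. Rerouting through regular shells is modelled on \cite{DGc}, and the hierarchical treatment of the defects follows an idea of G\'acs \cite{Gacs}. The proposition also shortens the proof of Theorem~\ref{thm:flat}. That proof follows the scheme of \cite{GM,DGu}, namely optimal bi-Lipschitz constants and Cameron--Martin shifts which force a geodesic through a shortcut; compare also \cite{BK}.

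Third, an isometry is a priori only a H\"older homeomorphism. We show that about every point, at suitable radii, metric balls are roughly round in both manifolds. This implies quasiconformality by a criterion of Ntalampekos \cite{Nta}, which extends that of Heinonen and Koskela \cite{HK}. As in Mostow's theorem \cite{Mos}, we then differentiate and use ergodicity.

Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:defects} the comparison tools. Sections~\ref{sec:flat}, \ref{sec:curved} and \ref{sec:rigid} prove Theorems~\ref{thm:flat}, \ref{thm:exist} and \ref{thm:rigid}.

\subsection{Basic notation}

By Nash's theorem we regard $(M,g)$ as a submanifold of $\R^N$. In Sections~\ref{sec:prelim} and \ref{sec:defects} we also allow $M$ to be a $d$-plane. We write $|\cdot|$ for the norm of $\R^N$, and set
\[
B_r(z)=\{x\in M:|x-z|<r\},\qquad A_{r,R}(z)=B_R(z)\setminus\overline{B_r(z)} .
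\]
A \textit{site} is a pair $s=(z,r)$ with $z\in M$, and $tB_s:=B_{tr}(z)$. The set $\mathcal S_r$ consists of the sites of radius $r$ centered in a fixed maximal $r/2$-separated subset of $M$. Constants $c,C$ may depend on $d$, $\gamma$, $M$, $\mathsf K$, $\varphi$ and the chosen flat metric.

For a length metric $D$, we write $\len(P)$ for the length of a continuous path $P$, and $D(\cdot,\cdot;U)$ for the internal metric on $U$. For open $U$, $\len(P\cap U)$ is the sum of the lengths of $P$ over the components of $P^{-1}(U)$. The metric $e^{\xi f}\cdot D$ is obtained by weighting $D$-lengths by $e^{\xi f}$. All $\sigma$-algebras are completed.

\section{Properties of log-correlated fields and flat metrics}\label{sec:prelim}

In Section~\ref{sec:ambient} we introduce the ambient field and prove a decoupling inequality. In Section~\ref{sec:weak} we state the results of \cite{CZ} that we use, and derive estimates for tangent metrics.

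\subsection{The ambient field}\label{sec:ambient}

Let $H$ be the whole-space log-correlated Gaussian field (LGF) on $\R^N$. It has covariance $-\log|x-y|$ on test functions of mean zero \cite{DRSV}. Fix a smooth radial probability density supported in $\{9<|x|<10\}$. Let $H_r(z)$ be the average of $H$ against this density, dilated by $r$ and centered at $z$. We normalize $H_1(0)=0$ and set
\[
w(z,r):=r^{\xi Q}e^{\xi H_r(z)} .
\]
Smooth densities on submanifolds have finite logarithmic energy, so $H$ can be restricted to $M$. Its restriction to a $d$-plane is an LGF on that plane.

The next lemma uses the covariance splitting of \cite{JSW}.

\begin{lemma}\label{lem:couple}
Let $M$ be closed. Then $H|_M$ is a log-correlated field on $(M,g)$. Every log-correlated field $h$ on $(M,g)$ can be coupled with $H$ so that $h-H|_M$ is continuous.
\end{lemma}

\begin{proof}
The covariance kernel of $H|_M$ is $-\log|x-y|$ plus a smooth function. In a chart, Taylor expansion writes it as $-\log|x-y|_{g(x)}$, plus a smooth function, plus an asymptotic series of terms homogeneous of degrees $1,2,\dots$ in $x-y$. Hence the covariance operator $C_1$ is classical, with the required principal symbol.

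Let $C_2$ be the covariance of $h_0$. Then $C_1-C_2$ has order $-d-1$. So if $R$ is a large multiple of $(1-\Delta_g)^{-(d+1)/2}$, then $0\le R+C_1-C_2\le2R$. A Gaussian field with covariance at most $2R$ has increments of variance $O(d_g(x,y)^{1/2})$, so it is continuous. Since $C_1+R=C_2+(R+C_1-C_2)$, the fields $H|_M$ and $h_0$ have the same law after independent continuous fields are added to them. This gives the coupling.
\end{proof}

For open $U\subset\R^N$, let $\mathcal H(U)$ be the closed span of the variables $(H,\phi)$ with $\phi\in C_c^\infty(U)$ of mean zero. Let $\F(U)$ be the $\sigma$-algebra it generates. An event is \textit{local at $(z,r)$} if it belongs to $\F(\{|x-z|<10r\})$.

\begin{lemma}\label{lem:decouple}
The correlation between an element of $\mathcal H(\{|x|<\rho\})$ and an element of $\mathcal H(\{|x|>1\})$ is at most $C\rho$. Moreover, there is $C_0\ge4$ with the following property. Let $U_1,\dots,U_n$ be either balls of radius $10r$ whose centers are pairwise $C_0nr$ apart, or shells $\{\rho_i/4<|x-z|<4\rho_i\}$ with $\rho_{i+1}\ge C_0\rho_i$. If $X_i\ge0$ is $\F(U_i)$-measurable, then
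\begin{equation}\label{eq:decouple}
\E\prod_iX_i\le\prod_i\E[X_i^2]^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_\pm$ be the norms of $\dot H^{\pm N/2}$, normalized so that $\Var(H,\phi)=\|\phi\|_-^2$ and the two norms are dual. The norm $\|\cdot\|_+$ is scale invariant. Let $\phi$ and $\psi$ have mean zero and be supported in $\{|x|<\rho\}$ and $\{|x|>1\}$. We may assume $\rho\le1/8$. Put $u=-\log|\cdot|*\psi$.

For $|x|\le1/4$ and $|\alpha|\ge1$, the derivative $\partial^\alpha u(x)$ is the pairing of $\psi$ with $y\mapsto-\partial_x^\alpha\log|x-y|$, smoothly cut off on $\{|y|\le1/2\}$. The dyadic piece of this function at $|y|\asymp2^j$ has $\|\cdot\|_+$-norm $O(2^{-j})$. So $|\partial^\alpha u(x)|\le C_\alpha\|\psi\|_-$. Multiplying $u-u(0)$ by a cutoff at scale $\rho$ now gives $|(\phi,u)|\le C\rho\|\phi\|_-\|\psi\|_-$. This is the first claim.

If $C_0$ is large, the correlations of $\mathcal H(U_i)$ with the other spaces sum to at most $1$. Hence $\Var\sum v_i\le2\sum\Var v_i$ for $v_i\in\mathcal H(U_i)$. By \cite[Theorem 1(i)]{CDP}, a bound $\Var\sum v_i\le q\sum\Var v_i$ for finite-dimensional Gaussian spaces implies $\E\prod X_i\le\prod\|X_i\|_{L^q}$. Martingale approximation gives \eqref{eq:decouple}.
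\end{proof}

\subsection{Weak exponential metrics and tangent metrics}\label{sec:weak}

A \textit{weak $\gamma$-exponential metric} \cite[Section 1.2]{CZ} is a measurable map $h\mapsto D_h$ from generalized functions on $\R^d$ to metrics inducing the Euclidean topology. The following properties are required when $h$ is an LGF plus a continuous function.
\begin{enumerate}
\item[I.] Almost surely, $D_h$ is a length metric.
\item[II.] For deterministic open $U$, the metric $D_h(\cdot,\cdot;U)$ is determined by $h|_U$.
\item[III.] Almost surely, $D_{h+f}=e^{\xi f}\cdot D_h$ for all continuous $f$.
\item[IV.] The map commutes almost surely with each deterministic translation.
\item[V.] For an LGF $h$, the metrics $D_h(r\cdot,r\cdot)/\bar w(r)$, $r>0$, are tight, and their limits induce the Euclidean topology.
\end{enumerate}
Here $\bar w(r)=r^{\xi Q}e^{\xi\bar h_r}$, and $\bar h_r$ is the average of $h$ on $\partial B_r(0)$. Such a metric exists by \cite[Theorem 1.3]{CZ}, and the power $r^{\xi Q}$ in Axiom V is \cite[Theorem 1.6]{CZ}. We also use two bounds for an LGF, both uniform in $r$ \cite[Propositions 4.7 and 4.11]{CZ}.
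\begin{itemize}
\item[(M1)] $D_h(\partial B_r(0),\partial B_{2r}(0))/\bar w(r)$ has bounded negative moments of all orders.
\item[(M2)] If $K$ is a connected compact subset of an open set $U$, then $\sup_{x,y\in rK}D_h(x,y;rU)/\bar w(r)$ has bounded moments of each positive order less than $2d/(\xi\gamma)$.
\end{itemize}
By (M1), $D_h$ is proper, so geodesics exist.

Fix such a metric. For a $d$-plane $\Pi\subset\R^N$, let $D_\Pi$ be the metric of $H|_\Pi$. It is defined through an isometry of $\Pi$ with $\R^d$, and by Theorem~\ref{thm:flat} the choice of isometry will not matter. Let $T_z$ be the affine tangent plane at $z\in M$, and $\pi_z$ the orthogonal projection onto it. The \textit{tangent metric} is
\[
D_z(x,y):=D_{T_z}(\pi_zx,\pi_zy),\qquad x,y\in M\text{ near }z .
\]
If $M$ is a plane, then $D_z=D_M$ for all $z$. For a site $s=(z',r')$, put
\[
\iota(z,s):=(|z-z'|+r')^2/r' .
\]
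The map $\pi_z$ moves points of $10B_s$ by at most $C\iota(z,s)r'$. When $M$ is curved, we consider $D_z$ on $B_s$ only if $\iota(z,s)$ is less than a small constant.

We attach two quantities to a length metric $D$ and a site $s=(z,r)$. The \textit{modulus} $\mathsf M(s)$ is the least $t\ge1$ such that
\begin{equation}\label{eq:mod}
t^{-1}(|x-y|/r)^{1/\theta}\le D(x,y;6B_s)/w(s)\le t\,(|x-y|/r)^\theta\qquad\text{for }x,y\in5\overline{B_s},
\end{equation}
where $\theta$ is the constant of the next lemma. The \textit{shell ratio} is
\[
Y(z,r):=\log\Big(1+\frac{\sup_{u,v\in\partial B_r(z)}D(u,v;A_{r/2,2r}(z))}{D(\partial B_{r/2}(z),\partial B_r(z))}\Big).
\]
The shell $(z,r)$ is \textit{$\mathsf A$-regular} if $Y(z,r)\le\log\mathsf A$. For a tangent metric, Axioms II and III show that $\mathsf M(s)$ is local at $s$, and that $Y(z,r)$ is measurable for $\F(\{r/4<|x-z|<4r\})$.

\begin{lemma}\label{lem:mod}
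There is $\theta\in(0,1)$, depending only on $d$ and $\gamma$, such that the following holds for $t\ge1$.
\begin{enumerate}
\item[(i)] If $s'=(z',r')$, $r'\le r$ and $|z-z'|\le10r$, then
\[
\PP\Big[\sup_{x,y\in3B_{s'}}D_{z'}(x,y;4B_{s'})>t(r'/r)^\theta w(z,r)\Big]\le Ct^{-\theta}(r'/r)^{d+\theta}.
\]
\item[(ii)] For a tangent metric, $\PP[\mathsf M(s)>t]\le Ct^{-\theta}$ and $\PP[Y(s)>t]\le Ce^{-ct}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the supremum in (i) as $Xw(s')$, so that $X$ is local at $s'$. Replacing a spherical average by $H_{r'}(z')$ adds a Gaussian of bounded variance. So by (M2), $X$ has bounded moments of each order less than $2d/(\xi\gamma)$.

The variable $H_{r'}(z')-H_r(z)$ has variance at most $\log(r/r')+C$. Its projection onto $\mathcal H(\{|x-z'|<10r'\})$ has bounded variance, as one sees by telescoping over scales and using Lemma~\ref{lem:decouple}. The remaining part is independent of $X$. Take $p=\sqrt{2d}/\xi$, which is less than $2d/(\xi\gamma)$. H\"older's inequality gives
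\[
\E\big[(Xw(s')/w(z,r))^p\big]\le C(r'/r)^{\xi Qp-\xi^2p^2/2}=C(r'/r)^{\sqrt{2d}\,Q-d}.
\]
The exponent exceeds $d$, so (i) follows from Markov's inequality.

For (ii), we may work in the tangent plane. A union bound in (i), over the sites of all dyadic radii below $r$, gives the upper bound in \eqref{eq:mod}. The same union bound with (M1) gives the lower bound, after decreasing $\theta$. Finally, join two points of $\partial B_r(z)$ by steps along the sphere of size $c\,\mathsf M(s)^{-C}r$. Near-geodesics for such steps stay in $A_{r/2,2r}(z)$. Hence $Y(s)\le C\log\mathsf M(s)+C$.
\end{proof}

\section{Comparison of metrics in the presence of rare defects}\label{sec:defects}

In this section we show that two length metrics which are close at most small sites are close at a larger scale. We call $P'$ a \textit{$\rho$-rerouting} of a path $P$ if $P'$ lies within Euclidean distance $\rho$ of $P$, and its endpoints lie within $\rho$ of the corresponding endpoints of $P$.

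\subsection{Rerouting around bad sites}

\begin{prop}\label{prop:reroute}
For each $a\ge8d$ there is $p_a>0$ such that, for each $\mathsf A>1$, there are $c,C,\ell_*>0$ with the following property. Let $z\in M$, $0<r_0<r$ and $\ell\ge\ell_*$. Let $D$ be a random length metric on $B_{8r}(z)$ inducing its topology. Assume:
\begin{itemize}
\item[\textup{(H1)}] For $z'\in B_{7r}(z)$ and $\rho\in[r_0,\sqrt{r_0r}]$, the event that the shell $(z',\rho)$ is $\mathsf A$-regular belongs to $\F(\{\rho/4<|x-z'|<4\rho\})$ and has probability at least $1-p_a$.
\item[\textup{(H2)}] Each $s\in\mathcal S_{r_0}$ centered in $B_{7r}(z)$ is declared good or bad by an event local at $s$, and is bad with probability at most $e^{-a\ell}$.
\end{itemize}
Let $\G$ be the union of the balls $B_s$ over good sites. With probability at least $1-C(r_0/r)^{a/4-d}$, every path $P$ in $B_{6r}(z)$ has $C\sqrt{r_0r}$-reroutings $P'$ and $P''$ such that
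\[
P'\subset\G,\qquad\len(P')\le(1+e^{-c\ell})\len(P),\qquad\len(P'')\le(1+e^{-c\ell})\len(P\cap\G).
\]
\end{prop}

\begin{proof}
We may assume that $r/r_0$ is large. All sets below are considered in $B_{13r/2}(z)$ only. Put
\[
\ell_k=2^k\ell,\qquad r_{k+1}=e^{\ell_k}r_k,\qquad n_k=\lfloor\ell_k/(50\log C_0)\rfloor .
\]
Let $k_*$ be the largest $k$ with $r_k\le\sqrt{r_0r}$. Then $\ell_{k_*}\ge\frac14\log(r/r_0)$.

\step{Step 1: Good sites of higher level.} Given the good sites of $\mathcal S_{r_k}$, with $k<k_*$, we call $s\in\mathcal S_{r_{k+1}}$ good if the following two conditions hold.
\begin{itemize}
\item[(a)] There are no $20$ bad sites of $\mathcal S_{r_k}$, centered in $3B_s$, that are pairwise $20C_0r_k$ apart.
\item[(b)] For each $(z',r_k)\in\mathcal S_{r_k}$ centered in $2B_s$, and each $b\in\{1,\dots,40\}$, at least half of the shells $(z',C_0^ir_k)$ with $bn_k<i\le(b+1)n_k$ are $\mathsf A$-regular.
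\end{itemize}
This event is local at $s$. Suppose that sites of level $k$ are bad with probability at most $e^{-a\ell_k}$. By \eqref{eq:decouple}, even with the exponent $1/2$ weakened to $1/4$, the site $s$ is bad with probability at most
\[
\big(Ce^{d\ell_k}e^{-a\ell_k/4}\big)^{20}+Ce^{d\ell_k}2^{n_k}p_a^{n_k/8}\le e^{-a\ell_{k+1}},
\]
provided $p_a$ is small and $\ell_*$ is large. By induction and a union bound, all sites of level $k_*$ are good with the stated probability. We work on this event. Let $\G_k$ be the union of the good balls of level $k$. Then $\G_0=\G$, and $\G_{k_*}$ is the whole region.

\step{Step 2: Surrounding the defects.} Let $Z_k=\G_{k+1}\setminus\G_k$ and $x\in Z_k$. Then $x\in B_s$ for a good site $s$ of level $k+1$, and $x\in B_{r_k}(z')$ for a site of level $k$. By (a), the set $2B_s\setminus\G_k$ is covered by $19$ balls of radius $21C_0r_k$. Each of them meets at most two of the $40$ regions
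\[
\{y:C_0^{bn_k}r_k\le|y-z'|<C_0^{(b+1)n_k}r_k\}.
\]
So one of these regions lies in $\G_k$. Together with (b), this gives radii $\rho<R<r_{k+1}$ with three properties: $x\in B_\rho(z')$; the set $B_{3R}(z')\setminus B_\rho(z')$ lies in $\G_k$; and $A_{\rho,R}(z')$ contains at least $n_k/3$ disjoint regular shells $A_{\rho_i/2,2\rho_i}(z')$.

We call $B_\rho(z')$ the inner ball and $B_R(z')$ the outer ball. Only finitely many such balls occur. By Vitali's lemma we can select pairwise disjoint outer balls whose triples cover $Z_k$. The corresponding inner balls then cover $Z_k$.

\step{Step 3: Surgery.} We claim that every path $P$ has a $2r_{k+1}$-rerouting $\widetilde P\subset P\cup\G_k$ which avoids $Z_k$ and satisfies
\begin{equation}\label{eq:surgery}
\len(\widetilde P\cap\G_k)\le(1+\delta_k)\len(P\cap\G_k),\qquad\delta_k:=\mathsf A(1-1/\mathsf A)^{n_k/3-1}.
\end{equation}
First delete an initial and a final piece of $P$, so that its endpoints lie outside the selected outer balls. If $P$ is contained in one outer ball, replace it by a point of the boundary of that ball.

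Now treat the selected balls one at a time. Suppose that the current path meets the inner ball. Let $\rho_1<\dots<\rho_n$ be the radii of the regular shells, let $\alpha_i=D(\partial B_{\rho_i/2}(z'),\partial B_{\rho_i}(z'))$, and let $S_i=\alpha_1+\dots+\alpha_i$. The part of the path between its first and last visits to $\partial B_{\rho_i}(z')$ has length at least $S_i$ in $\G_k$. It can be replaced by a path in $A_{\rho_i/2,2\rho_i}(z')$ of length at most $\mathsf A\alpha_i$. The new path avoids the inner ball, and its length in $\G_k$ has increased by at most $\mathsf A\alpha_i-S_i$.

If this number is nonpositive for some $i$, we use that $i$. Otherwise $S_{i-1}\le(1-1/\mathsf A)S_i$ for all $i$. We then use $i=1$, and the increase is at most $\delta_kS_n$. The number $S_n$ is at most the length of the original path in the intersection of $\G_k$ with the outer ball. The outer balls are disjoint, so \eqref{eq:surgery} follows.

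\step{Step 4: Iteration.} If $P\subset\G_{k+1}$, then $\widetilde P\subset\G_k$. Applying Step 3 for $k=k_*-1,\dots,0$ therefore gives $P'$. For any $P$ we have $\len(\widetilde P\cap\G_{k+1})\le\len(\widetilde P\cap\G_k)$. Applying Step 3 for $k=0,\dots,k_*-1$ therefore gives $P''$. Finally, $\prod_k(1+\delta_k)\le1+e^{-c\ell}$ and $\sum_{k\le k_*}r_k\le2\sqrt{r_0r}$.
\end{proof}

\begin{remark}\label{rem:aux}
The event in (H2) may also depend on finitely many auxiliary variables $X_{s,j}$ attached to $s$, under the following condition. The pair $(H,X)$ is centered Gaussian, and its covariance lies between $2/3$ and $4/3$ times that of $(H,G)$, where the $G_{s,j}$ are independent standard Gaussians independent of $H$. Indeed, the variance bound in the proof of Lemma~\ref{lem:decouple} then holds with $q=4$ for the enlarged spaces. This is all that Step 1 uses.
\end{remark}

\subsection{Comparing two metrics}

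Let $D_1,D_2$ be length metrics. A site $s$ is \textit{$\lambda$-good} for $(D_1,D_2)$ if, for both orderings $(i,j)$ of $\{1,2\}$, there is $b>0$ such that
\[
x\in\overline{B_s},\ \ D_i(x,y)\le b\quad\Longrightarrow\quad y\in3B_s,\ \ D_j(x,y;4B_s)<\lambda b .
\]

\begin{cor}\label{cor:compare}
Suppose that Proposition~\ref{prop:reroute} applies with $D=D_1$, the good sites being those that are $\lambda$-good for $(D_1,D_2)$. On its event, for both orderings $(i,j)$, every path $P$ in $B_{5r}(z)$ has a $C\sqrt{r_0r}$-rerouting whose $D_j$-length is at most $\lambda(1+e^{-c\ell})$ times the $D_i$-length of $P$.
\end{cor}

\begin{proof}
We may assume that $P$ has finite $D_i$-length. For $(i,j)=(1,2)$, first reroute $P$ into $\G$. From the current point, choose a good site containing it, and follow the path for $D_1$-length $b$. Replace this piece by a path of $D_2$-length less than $\lambda b$. Repeat, and discard the last incomplete piece.

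For $(i,j)=(2,1)$, follow $P$ until it meets $\overline\G$, and make the same replacement with the roles of the metrics exchanged. Repeat. The resulting path has $D_1$-length in $\G$ at most $\lambda$ times the $D_2$-length of $P$. Now take its rerouting $P''$.
\end{proof}

To check that a site $s$ is good, we use the local distance
\[
\widehat D(x,y):=D\big(x,\{y\}\cup\partial(3B_s)\big),\qquad x\in\overline{B_s},\ y\in3\overline{B_s}.
\]
We write $\|\cdot\|_s$ for the supremum norm over these pairs. Let $\alpha=D_1(B_s,\partial(3B_s))$, $1\le\lambda\le5$ and $0<\kappa\le1/100$. Taking $b=\alpha/100$ shows that
\begin{equation}\label{eq:criterion}
\widehat D_j\le\lambda\widehat D_i+\kappa\alpha\ \text{ for both orderings}\quad\Longrightarrow\quad s\text{ is }(\lambda+101\kappa)\text{-good}.
\end{equation}

\subsection{The endpoints}

Rerouting moves the endpoints of a path, so we need a modulus of continuity for LFPP. Fix a smooth function $\varphi$ on $M$ and a constant $\mathsf a>0$, and put
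\begin{equation}\label{eq:De}
D^\e:=\mathsf a^{-1}\e^{\xi Q-1}\mathcal L^{\e,e^{2\varphi}g}_{H|_M-Q\varphi}.
\end{equation}
After decreasing $\theta$, assume $\theta<\xi(Q-\sqrt{2d})/2$. Put $\zeta=\theta/30$. From now on we fix $a$ with $\zeta(a/4-d)\ge3d$.

For $s=(z,r)$, let $\mathcal R(s,\lambda)$ be the following event. For both orderings of the pair $(D_z,D^\e)$, every path in $5B_s$ has an $r^{1+\zeta/3}$-rerouting whose length in the second metric is at most $\lambda$ times the length of the original path in the first.

\begin{lemma}\label{lem:ends}
Fix $R>0$ and $\lambda\ge1$. Let $r\in[\e^{0.9},R]$, and let $\rho\le r$ be small. Suppose that $\PP[\mathcal R(s',\lambda)]\ge1-(r')^{2d}$ for all sites $s'$ of radius $r'\in[\e^{1-\zeta},\rho]$. Put $\eta=(\rho/r)^\zeta+\e^\zeta$. Then for each $z$, with probability at least $1-C\eta$,
\[
D^\e(x,y)\le C\lambda\eta\,w(z,r)\qquad\text{for all }x,y\in B_{6r}(z)\text{ with }|x-y|\le\rho .
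\]
Here $C$ may depend on $R$.
\end{lemma}

\begin{proof}
Let $\rho_0=\rho$ and $\rho_{j+1}=\rho_j^{1+\zeta/3}$. Let $J$ be the first index with $\rho_J<\e^{1-\zeta}$, so that $2^J\le(\log\e^{-1})^C$. By union bounds, the following hold with probability at least $1-C\eta$.

For $j<J$, every $s'\in\mathcal S_{\rho_j}$ centered in $B_{8r}(z)$ satisfies $\mathcal R(s',\lambda)$ and the diameter bound of Lemma~\ref{lem:mod}(i) with $t=1$. In addition, on $B_{8r}(z)$ the mollified field is at most $H_r(z)+(Q-\theta/\xi)\log(r/\e)+C$. For the last bound, note that $Q-\theta/\xi>\sqrt{2d}+\theta/\xi$, and apply the Borell--TIS inequality in each of $O((r/\e)^d)$ balls of radius $\e$.

A pair of points at distance at most $\rho_j$, with $j<J$, lies in some $3B_{s'}$. Rerouting a tangent path between them gives a path of $D^\e$-length at most $2\lambda(\rho_j/r)^\theta w(z,r)$, and leaves two gaps of size at most $\rho_{j+1}$. We iterate, and fill the last $2^J$ gaps with Riemannian geodesics. Each of these has $D^\e$-length at most $C\e^{-\zeta}(\e/r)^\theta w(z,r)\le C\e^{2\zeta}w(z,r)$. The total is at most
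\[
C\lambda\Big(\sum_j2^j(\rho_j/r)^\theta+2^J\e^{2\zeta}\Big)w(z,r)\le C\lambda\eta\,w(z,r).\qedhere
\]
\end{proof}

\section{The flat metric: proof of Theorem~\ref{thm:flat}}\label{sec:flat}

In this section $M=\R^d=\R^N$, $h=H$ and $D=D_h$. We take $\varphi=0$ and $\mathsf a=1$ in \eqref{eq:De}. We first show that subsequential limits of $D^\e$ are bi-Lipschitz equivalent to $D$, and then that the two optimal constants agree.

\subsection{Comparison up to constants}

By Lemma~\ref{lem:mod}(ii), (H1) holds for $D$ with some $\mathsf A$. On a site $s$ of radius $\e$, both $D/w(s)$ and $D^\e/w(s)$ are tight metrics inducing the Euclidean topology. So for large $\lambda$, the site is $\lambda$-good with probability at least $1-e^{-a\ell_*}$.

Apply Corollary~\ref{cor:compare} with $r_0=\e$. It verifies the hypothesis of Lemma~\ref{lem:ends}, and it also compares $D^\e$ with $D$ in every fixed ball. Since $D$ is proper, we obtain the following. Every sequence of values of $\e$ tending to $0$ has a subsequence along which $(D,D^\e)$ converges in law to a pair $(D,\widetilde D)$ with $C^{-1}D\le\widetilde D\le CD$. Moreover, $D^\e$-geodesics between two fixed points exist and stay in $B_R(0)$, with probability tending to $1$ as $\e\to0$ and then $R\to\infty$.

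Fix such a subsequence. Let $c_*\le C_*$ be the optimal deterministic constants with $c_*D\le\widetilde D\le C_*D$ almost surely. Then
\begin{equation}\label{eq:base}
c_*D-o(1)\le D^\e\le C_*D+o(1),
\end{equation}
where $o(1)$ tends to $0$ in probability, uniformly on bounded sets. Suppose, for contradiction, that $c_*<C_*$, and put $m=(c_*+C_*)/2$.

\begin{lemma}\label{lem:count}
There is $p>0$ with the following property. Suppose that each $s\in\mathcal S_r$ is declared good by a local event of probability at least $1-p$, as in (H2) or Remark~\ref{rem:aux}, and that good sites have $\mathsf M(s)\le t$. Fix $x\ne y$ and $R$. With probability tending to $1$ as $r\to0$, uniformly in these events, every path $P$ from $x$ to $y$ in $B_R(0)$ satisfies
\[
\sum_sw(s)\ge D(x,y)/(10t).
\]
The sum is over good sites with $P\cap\overline{B_s}\ne\emptyset$ and $x,y\notin5B_s$.
\end{lemma}

\begin{proof}
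Take $p=e^{-a\ell_*}$. Whenever $P$ meets a closed good ball $\overline{B_s}$, jump to its last visit to that ball, along a path in $6B_s$ of length at most $3tw(s)$. The new path has length at most $3t\sum w(s)$ in $\G$, where for now the sum includes the sites near $x$ and $y$. Apply Proposition~\ref{prop:reroute} to it. The displacement of the endpoints and the boundedly many sites near $x,y$ contribute $o(1)$.
\end{proof}

\subsection{Forcing a geodesic through a shortcut}

A \textit{gadget} is a triple $(u,v,\delta)$ with $\delta\in(0,1/4)$, $|u|=|v|=1-\delta$ and $|u-v|>10\delta$. For a ball $U=B_\varrho(z)$, put $u_U=z+\varrho u$, $v_U=z+\varrho v$ and
\[
\Lambda(U):=D\big(B_{2\delta\varrho}(u_U),B_{2\delta\varrho}(v_U);B_{2\varrho}(z)\big).
\]
The ball $U$ is a \textit{shortcut} for the gadget if $D^\e(u_U,v_U;U)\le m\Lambda(U)$.

The next lemma is deterministic. In it, $B_j$ means $B_j(0)$.

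\begin{lemma}\label{lem:force}
Fix a gadget, numbers $t\ge1$ and $\tau>0$, and a ball $U=B_\varrho(z)$ with $B_{2\varrho}(z)\subset B_1$. There are $\beta,L_0>0$ and a finite family of smooth functions $f\le0$, supported in $B_3$ and at most $-\beta$ on a neighborhood of $\overline U$, with the following property.

Let $D$ be a proper length metric satisfying \eqref{eq:mod} with $B_s=B_1$ and $w(s)=1$. Let $x,y\notin B_5$ be joined by a $D$-geodesic that meets $\overline{B_1}$. Then there is $f$ in the family such that, for $D'=e^{\xi f}\cdot D$, every $D'$-geodesic from $x$ to $y$ has a subpath in $B_4$, from some $u'$ to some $v'$, whose $D'$-length $L$ satisfies
\[
L\ge e^{-\xi\beta}\Lambda(U)\ge L_0,\qquad D'(u',u_U)\le\tau L,\qquad D'(v',v_U)\le\tau L .
\]
\end{lemma}

\begin{proof}
Put $\omega_-(\rho)=t^{-1}\rho^{1/\theta}$ and $\omega_+(\rho)=t\rho^\theta$. A path in $\overline{B_5}$ of diameter at least $\rho$ has $D$-length at least $\omega_-(\rho)$. By chaining, the internal diameter of a fixed compact set in a fixed connected neighborhood is bounded uniformly over the metrics under consideration.

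Let $\mathsf p,\mathsf q\in\partial B_3$ be points of $\overline{B_3}$ that are $D$-closest to $x$ and $y$. Put $c_0=\omega_-(1)$. Since a geodesic meets $\overline{B_1}$, we have $D(x,y)\ge D(x,\mathsf p)+D(\mathsf q,y)+c_0$. Therefore
\begin{equation}\label{eq:pq}
D(x,\mathsf q)\ge D(x,\mathsf p)+c_0,\qquad D(\mathsf p,y)\ge D(\mathsf q,y)+c_0,
\end{equation}
and $|\mathsf p-\mathsf q|\ge\rho_0$ for some $\rho_0=\rho_0(t)>0$.

\step{Step 1: Two tubes.} Given $p_1,p_2\in\partial B_3$ with $|p_1-p_2|\ge\rho_0/2$, choose disjoint paths $\Gamma_1$ from $u_U$ to $p_1$ and $\Gamma_2$ from $v_U$ to $p_2$. They leave $U$ radially, do not return to $\overline U$, and are radial segments outside $\overline{B_2}$. By compactness, we can do this with a uniform $\rho_1>0$ such that:
\begin{itemize}
\item $\Gamma_1$ and $\Gamma_2$ are at distance at least $10\rho_1$;
\item outside $B_{3\delta\varrho/2}(u_U)\cup B_{3\delta\varrho/2}(v_U)$, they are at distance at least $10\rho_1$ from $U$, and each avoids the ball about the starting point of the other.
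\end{itemize}
We also require $10\rho_1<\min(\rho_0,\delta\varrho/2)$ and $\omega_+(10\rho_1)<c_0/2$.

Put $\sigma=\omega_-(\rho_1)/10$, and choose $\rho_2<\rho_1$ with $\omega_+(2\rho_2)\le\sigma$. Take $p_1,p_2$ from a finite net of $\partial B_3$, within $\rho_2$ of $\mathsf p$ and $\mathsf q$. Let $\Gamma_i^\circ=\Gamma_i\cap\overline{B_{3-\rho_2}}$. Now make the following choices in order.
\begin{itemize}
\item Choose $\beta$ with $e^{-\xi\beta}D(u_U,v_U;U)\le\sigma$. Put $L_0=e^{-\xi\beta}\omega_-(\delta\varrho)$ and $\sigma'=\min(\sigma,\tau L_0/2)$.
\item Choose $\rho_3<\rho_2/2$ with $\omega_+(2\rho_3)\le\sigma'$.
\item Choose $\beta'$ such that $e^{-\xi\beta'}$ times the internal diameter of $\Gamma_i^\circ$ in its $\rho_3$-neighborhood is at most $\sigma'$.
\end{itemize}
Let $f=-\beta\phi_0-\beta'(\phi_1+\phi_2)$, where the $\phi_i$ are smooth with values in $[0,1]$. The function $\phi_0$ equals $1$ near $\overline U$ and is supported within $\rho_1$ of $U$. For $i=1,2$, the function $\phi_i$ equals $1$ within $\rho_3$ of $\Gamma_i^\circ$, and its support $N_i$ lies within $2\rho_3$ of $\Gamma_i^\circ$. Only finitely many $f$ arise.

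Every point of $N_1$ is within $D'$-distance $\tau L_0$ of $u_U$, and likewise for $N_2$ and $v_U$. Also
\begin{equation}\label{eq:cheap}
D'(x,y)\le D(x,\mathsf p)+D(\mathsf q,y)+5\sigma<D(x,y).
\end{equation}

\step{Step 2: The new geodesic.} By \eqref{eq:cheap}, a $D'$-geodesic from $x$ to $y$ meets $\supp f$. Let $P$ be its part between the first and last visits to $\overline{B_3}$. The two remaining parts have lengths at least $D(x,\mathsf p)$ and $D(\mathsf q,y)$. So they exceed these values by at most $5\sigma$, and $P$ has $D'$-length at most $5\sigma<\omega_-(\rho_1)$. Hence every piece of $P$ outside $\supp f$ has diameter less than $\rho_1$. In particular $P\subset B_4$.

Each endpoint of $P$ is therefore within $5\rho_1$ of $\mathsf p$ or $\mathsf q$. By \eqref{eq:pq} and the bound on $\omega_+(10\rho_1)$, the initial point is near $\mathsf p$ and the final point is near $\mathsf q$. So $P$ first meets $\supp f$ in $N_1$, and last meets it in $N_2$.

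Let $v'$ be the first point of $P$ in $N_2$, and $u'$ the last earlier point in $N_1$. Between them $f\ge-\beta$. This subpath has diameter at least $8\rho_1$, so it meets $\supp\phi_0$ and stays within $2\rho_1$ of $U$. It follows that it lies in $B_{2\varrho}(z)$, that $u'\in B_{2\delta\varrho}(u_U)$, and that $v'\in B_{2\delta\varrho}(v_U)$. Thus $L\ge e^{-\xi\beta}\Lambda(U)\ge L_0$.
\end{proof}

\subsection{Equality of the optimal constants}

\begin{lemma}\label{lem:noshort}
For every gadget, $\lim_{\varrho\to0}\limsup_{\e}\PP[B_\varrho(0)\text{ is a shortcut}]=0$, where $\e$ runs along the chosen subsequence.
\end{lemma}

\begin{proof}
Suppose not. Then there are $p_0>0$ and arbitrarily small $\varrho$ for which this probability is at least $p_0$ along a further subsequence of $\e$. We show that $C_*$ is not optimal. All events below are unchanged when a constant is added to $h$.

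\step{Step 1: Good sites.} Let $p$ be as in Lemma~\ref{lem:count}. Choose $t$ with $\PP[\mathsf M(s)>t]\le p/3$, and $n$ with $(1-p_0)^{n/2}\le p/3$. For a large constant $K$, put $r=K\varrho$. For each $s\in\mathcal S_r$, place $n$ balls of radius $\varrho$ in $\frac12B_s$, in fixed relative positions and pairwise $C_0n\varrho$ apart. By \eqref{eq:decouple}, one of them is a shortcut with probability at least $1-p/3$.

Apply Lemma~\ref{lem:force} to these $n$ positions, with $\tau=(C_*-m)/(4C_*)$. We get a finite family of functions $f$, and we write $f_s$ for $f$ rescaled to $s$. Let $V_{s,f}$ be the Cameron--Martin variable of $f_s$, defined by $\operatorname{Cov}(V_{s,f},(h,\phi))=(f_s,\phi)$. The covariance of $V_{s,f}$ and $V_{s',f'}$ is the $\dot H^{d/2}$ inner product of $f_s$ and $f'_{s'}$. It is at most $C(1+|z-z'|/r)^{-2d}$ in absolute value, where $z,z'$ are the centers. So the covariance matrix of these variables has bounded operator norm.

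In odd dimensions $V_{s,f}$ is not local, so we add noise. Let $G_{s,f}$ be independent standard Gaussians, independent of $h$, and put $X_{s,f}=\kappa V_{s,f}+G_{s,f}$. For a small constant $\kappa$, Remark~\ref{rem:aux} applies. Choose $K'$ with $\PP[\max_f|X_{s,f}|>K']\le p/3$. Call $s$ good if $\mathsf M(s)\le t$, one of its $n$ balls is a shortcut, and $\max_f|X_{s,f}|\le K'$.

The Gaussian tail bound gives $\PP[|X_{s,f}|\le K'\mid h]\le Ce^{-V_{s,f}}$. By the Cameron--Martin theorem, every measurable $\Psi\ge0$ that is invariant under adding constants satisfies
\begin{equation}\label{eq:CM}
\E\big[\Psi(h+f_s);\,|X_{s,f}|\le K'\big]\le C\,\E[\Psi(h)].
\end{equation}

\step{Step 2: Shortcuts on a geodesic.} Fix $x\ne y$ and a large $R$. Below we sum over sites centered in $B_{R+1}(0)$. Let $\mathcal A_s$ be the event that every $D$-geodesic from $x$ to $y$ has a subpath in $4B_s$, from some $u'$ to some $v'$ and of length $L\ge L_0w(s)$, for which there are $u'',v''\in B_s$ with
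\[
D(u',u'')\le\tau L,\qquad D(v',v'')\le\tau L,\qquad D^\e(u'',v'')\le mL .
\]
By \eqref{eq:base}, such a subpath satisfies $D^\e(u',v')\le C_*L-(C_*-m)L/2+o(1)$.

Color the sites with boundedly many colors, so that the balls $4B_s$ of one color are disjoint. Cut one geodesic at the endpoints of the subpaths of one color, and apply \eqref{eq:base} to the other pieces. With $\Sigma:=\sum_sw(s)\mathbf 1_{\mathcal A_s}$, this gives
\begin{equation}\label{eq:gain}
\Sigma\le CD(x,y),\qquad D^\e(x,y)\le C_*D(x,y)-c\Sigma+o(1),
\end{equation}
where $o(1)$ refers to $\e\to0$ with $r$ and $R$ fixed.

\step{Step 3: Counting.} For $\eta>0$ let $F_\eta=\{D^\e(x,y)\ge(C_*-\eta)D(x,y)\}$. Fix $\eta<\eta'<C_*$. Let $\Omega$ be the event that the conclusion of Lemma~\ref{lem:count} holds, that some $D$-geodesic $P$ from $x$ to $y$ lies in $B_R(0)$, and that each $4B_s$ has $D^\e$-diameter at most $(\eta'-\eta)D(x,y)$. Its probability tends to $1$ as $\e\to0$, then $\varrho\to0$, and then $R\to\infty$.

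On $\Omega\cap F_\eta$, let $s$ be a good site with $P\cap\overline{B_s}\neq\emptyset$ and $x,y\notin5B_s$. By Lemma~\ref{lem:force}, there is $f$ such that $\mathcal A_s$ occurs for $h+f_s$. Here we use that $f_s\le-\beta$ near the shortcut ball, so that its internal $D^\e$-distances are multiplied by at most $e^{-\xi\beta}$. The shift does not change $w(s)$ and does not increase $D(x,y)$. It decreases $D^\e(x,y)$ by at most the $D^\e$-diameter of $4B_s$. So $F_{\eta'}$ also occurs for $h+f_s$.

Apply \eqref{eq:CM} with $\Psi=\mathbf 1_{F_{\eta'}\cap\mathcal A_s}w(s)/D(x,y)$, and sum over $s$ and $f$. By Lemma~\ref{lem:count} and \eqref{eq:gain},
\[
\PP[\Omega\cap F_\eta]\le C\,\E\big[\Sigma/D(x,y);F_{\eta'}\big]\le C\eta'\,\PP[F_{\eta'}]+o(1).
\]
The constant $C$ does not depend on $x,y,R,\varrho,\eta$ or $\eta'$. Taking the three limits, and then $\eta'\downarrow\eta$, we get
\[
\PP\big[\widetilde D(x,y)>(C_*-\eta)D(x,y)\big]\le C\eta\,\PP\big[\widetilde D(x,y)\ge(C_*-\eta)D(x,y)\big].
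\]
Choose $\eta<1/C$ so that $C_*-\eta$ is not an atom of $\widetilde D(x,y)/D(x,y)$ for any rational $x\neq y$. Then $\widetilde D\le(C_*-\eta)D$ almost surely, a contradiction.
\end{proof}

\begin{prop}\label{prop:equal}
We have $c_*=C_*$.
\end{prop}

\begin{proof}
We use Lemma~\ref{lem:noshort} to improve $c_*$. Choose $t$ with $\PP[\mathsf M(s)>t]\le p/2$, and define $\omega_\pm$ as before. Put $c_1=c_*\omega_-(1/2)/(2C_*)$, and let $\rho_0>0$ satisfy $\omega_+(\rho_0)<c_1$. Choose $\delta<\rho_0/100$ with $10C_*\omega_+(10\delta)\le(m-c_*)c_1$. Then choose $\delta'\le\delta$ with $2C_*\omega_+(\delta')<c_*\omega_-(\delta)$. Consider the finitely many gadgets $(u,v,\delta)$ with $u,v$ in a $\delta'/2$-net of $\partial B_{1-\delta}(0)$.

Call $s\in\mathcal S_r$ good if $\mathsf M(s)\le t$ and $2B_s$ is not a shortcut for any of these gadgets. By Lemma~\ref{lem:noshort}, this has probability at least $1-p$ when $r$ is small and $\e$ is small depending on $r$.

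Let $P$ be a $D^\e$-geodesic from $x$ to $y$ that meets $\overline{B_s}$, where $s$ is good and $x,y\notin5B_s$. Rescale so that $B_s=B_1(0)$ and $w(s)=1$, and put $U=B_2(0)$. Take an excursion of $P$ in $U$ that meets $\overline{B_s}$. Let $u_1,v_1$ be its first and last points on $\partial B_{2-2\delta}(0)$. By \eqref{eq:base}, we have $D^\e(u_1,v_1)\ge c_*\omega_-(1/2)-o(1)$. Hence, outside an event of probability $o(1)$, $D(u_1,v_1)\ge c_1$ and $|u_1-v_1|\ge\rho_0$.

So one of our gadgets has $u_U$ and $v_U$ within $\delta'$ of $u_1$ and $v_1$. By the choice of $\delta'$, the $D^\e$-geodesics joining these nearby points stay in $U$. Since $U$ is not a shortcut,
\begin{align*}
D^\e(u_1,v_1)&\ge m\Lambda(U)-2C_*\omega_+(\delta')-o(1)\\
&\ge mD(u_1,v_1)-4C_*\omega_+(10\delta)-o(1)\ \ge\ c_*D(u_1,v_1)+(m-c_*)c_1/2-o(1).
\end{align*}
Sum these gains over the sites of one color, and apply \eqref{eq:base} to the rest of $P$. Lemma~\ref{lem:count} gives $D^\e(x,y)\ge(c_*+c)D(x,y)-o(1)$, with $c>0$ independent of $x,y$. This holds with probability tending to $1$ as $\e\to0$ and then $r\to0$. It contradicts the optimality of $c_*$.
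\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $\mathsf a_\e$ be the median of $D^\e(0,e_1)/D(0,e_1)$. By Proposition~\ref{prop:equal}, $\mathsf a_\e$ stays between positive constants as $\e\to0$, and $\mathsf a_\e^{-1}D^\e\to D$ in probability. The approximations do not depend on $D$, so any two weak metrics are proportional.

For a similarity $T$ of ratio $r$, the map $h\mapsto D_{h\circ T^{-1}-Q\log r}(T\cdot,T\cdot)$ is a weak metric. So it equals $c_TD$ for a constant $c_T$. If $T$ is orthogonal, comparing the laws of the distance from $0$ to $\partial B_1(0)$ gives $c_T=1$. If $T$ is a dilation, then $c_{T^n}=c_T^n$ is bounded above and below by Axiom V, so again $c_T=1$. Together with Axiom IV this proves the covariance.

It remains to show that $\mathsf a_\e$ converges. Fix $\delta>0$ and $\ell\ge\ell_*$ with $e^{-c\ell}\le\delta$. For small $\e_0$, \eqref{eq:criterion} shows that the site $(0,1)$ is $(1+\delta)$-good for $(\mathsf a_{\e_0}D,D^{\e_0})$ with probability at least $1-e^{-a\ell}$. By scale covariance, the same holds for $(\mathsf a_{\e_0}D,D^\e)$ at every site of radius $\e/\e_0$. Corollary~\ref{cor:compare} gives $\limsup_{\e\to0}|\log(\mathsf a_\e/\mathsf a_{\e_0})|\le2\delta$. So $\mathsf a_\e$ has a limit $\mathsf a\in(0,\infty)$.
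\end{proof}

\section{Curved backgrounds: proof of Theorem~\ref{thm:exist}}\label{sec:curved}

From now on $M$ is closed, and $\mathsf a$ in \eqref{eq:De} is the constant of Theorem~\ref{thm:flat} for the mollifier $\mathsf K$. We first compare neighboring tangent metrics. We then compare LFPP with the tangent metrics by induction on the scale.

\subsection{Changing the tangent plane}

\begin{lemma}\label{lem:planes}
Let $s=(z',r')$, and suppose that $\iota=\iota(z,s)$ is small. Then
\[
\PP\big[\|\widehat D_z-\widehat D_{z'}\|_s>\iota^cw(s)\big]\le C\iota^c .
\]
\end{lemma}

\begin{proof}
Rescale $s$ to $(0,1)$, and put $\Pi=T_{z'}$ and $\sigma=\iota^{1/3}$. In Steps 1 and 2, balls are taken in $\Pi$. We use the white-noise decomposition \cite{DRSV}
\[
H(x)=\int_0^\infty\!\!\int_{\R^N}\mathfrak K\big((x-y)/u\big)u^{-(N+1)/2}\,\mathcal W(dy,du),
\]
where $\mathfrak K$ is smooth, radial and supported in the unit ball. Write $H=H^{>\sigma}+H^{<\sigma}$ according to the value of $u$. The field $H^{>\sigma}$ is smooth and independent of $H^{<\sigma}$. We fix the additive constant by $H^{>1}(0)=0$. Then $\log w(s)$ is a Gaussian of bounded variance, so it suffices to prove the lemma without the factor $w(s)$.

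Let $\kappa>0$ be small and $t=\sigma^{-\kappa}$. For $x\in\overline{B_1}$, $y\in\overline{B_3}$ and a field $\mathsf h$ on $\Pi$, put
\[
\Theta(\mathsf h):=\min\big\{t,\,D_{\mathsf h}(x,\{y\}\cup\partial B_3)\big\}.
\]

\step{Step 1: The fine field has little influence.} Split the noise with $u<\sigma$ into independent blocks, according to cubes of side $\sigma$ in $\R^N$. Only $O(\sigma^{-d})$ blocks affect $\Theta(H|_\Pi)$. Resampling block $i$ changes the field on $\Pi$ only in a ball $B_{C\sigma}(z_i)$. Let $\Delta_i$ be the positive part of the resulting increase of $\Theta$.

Let $P$ be a geodesic from $x$ to $\{y\}\cup\partial B_3$ before resampling. By locality, $\Delta_i=0$ unless $\len(P)<t$ and $P$ meets $\overline{B_{C\sigma}(z_i)}$. Put $\rho=\sigma^{1-\kappa}$.

There are $O(\sigma^{-d\kappa})$ blocks within $2\rho$ of $x$ or $y$. For these, $\Delta_i$ is at most $t$, and at most the resampled diameter of $B_{C\sigma}(z_i)$. By Lemma~\ref{lem:mod}, they contribute at most $Ct^2\sigma^{\theta_1-d\kappa}$ to $\E\sum_i\Delta_i^2$, where $\theta_1>0$ does not depend on $\kappa$.

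By \eqref{eq:decouple}, there is $\mathsf A=\mathsf A(\kappa)$ such that, with probability at least $1-\sigma^{2d}$, every $z_i$ is the center of an $\mathsf A$-regular shell with radius in $[10C\sigma,\rho]$. Such a shell is not affected by resampling block $i$. For the remaining blocks we reroute $P$ in this shell, from its first to its last visit to the middle sphere. If $P$ ends inside that sphere, then the sphere meets $\partial B_3$, and we stop there instead. In both cases $\Delta_i$ is at most $\mathsf A$ times the distance across the shell. Hence
\[
\Delta_i\le\mathsf A\len(P\cap B_\rho(z_i)),\qquad\Delta_i\le\min(t,\mathsf A\Xi),
\]
where $\Xi$ is the largest diameter of the balls $B_\rho(z_i)$. The first bound gives $\sum_i\Delta_i\le C\mathsf A\sigma^{-d\kappa}t$. Lemma~\ref{lem:mod} gives $\E\min(1,\Xi)\le C\sigma^{\theta_1}$.

For $\kappa$ small we conclude that $\E\sum_i\Delta_i^2\le C\sigma^c$. By the Efron--Stein inequality,
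\begin{equation}\label{eq:ES}
\E\big[(\Theta(H|_\Pi)-F(H^{>\sigma}|_\Pi))^2\big]\le C\sigma^c,\qquad F(\phi):=\E\,\Theta(\phi+H^{<\sigma}|_\Pi).
\end{equation}
Weyl scaling gives $|F(\phi)-F(\phi')|\le t(e^{\xi\|\phi-\phi'\|}-1)$, with the supremum norm on $B_4$. Thus $F(\phi)$ and $F(\phi')$ differ by at most $Ct\|\phi-\phi'\|$ when $\|\phi-\phi'\|\le1$.

\step{Step 2: Moving the plane.} There is a rigid motion $T$ of $\R^N$ with $T\Pi=T_z$ which moves points of $\{|x|<10\}$ by at most $C\iota$. The field $H\circ T$ has the same decomposition in law as $H$, up to the additive constant $H^{>1}(T0)$. So \eqref{eq:ES} holds for $H\circ T$ with the same $F$, after this constant is subtracted.

With probability at least $1-C\sigma$, the gradients of $H^{>\sigma}$ and $H^{>1}$ are at most $\sigma^{-2}$ on $\{|x|<11\}$. The two coarse fields then differ by at most $C\sigma$, and $|H^{>1}(T0)|\le C\sigma$. Hence $|\Theta(H|_\Pi)-\Theta(H\circ T|_\Pi)|\le\sigma^c$ with probability at least $1-C\sigma^c$. By Theorem~\ref{thm:flat}, the metric of $H\circ T|_\Pi$ is $D_{T_z}(T\cdot,T\cdot)$.

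\step{Step 3: Uniformity.} Take a union bound over pairs $(x,y)$ in a net whose mesh is a small power of $\sigma$. Lemma~\ref{lem:mod}(ii) extends the estimate to all pairs and removes the truncation at $t$. On $4B_s\subset M$, the maps $\pi_z$ and $T\pi_{z'}$ differ by at most $C\iota$. They send $\partial(3B_s)$ to within $C\iota$ of the corresponding flat sphere. One more use of Lemma~\ref{lem:mod}(ii) completes the proof.
\end{proof}

\subsection{Induction on the scale}

\begin{lemma}\label{lem:start}
Let $\delta>0$. For each large $K$, and all $\e$ small depending on $K$, every site $s=(z,K\e)$ satisfies $\PP[\|\widehat D^\e-\widehat D_z\|_s>\delta w(s)]\le\delta$.
\end{lemma}

\begin{proof}
Put $\e'=\e e^{-\varphi(z)}$. Let $h_\e$ be the mollification of $H|_M$ with respect to $e^{2\varphi}g$, and let $h^z_{\e'}$ be the flat mollification of $H|_{T_z}$ at radius $\e'$. For $x\in4B_s$ we have
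\begin{equation}\label{eq:moll}
\Var\big(h_\e(x)-h^z_{\e'}(\pi_zx)\big)\le C_K\e .
\end{equation}
Indeed, after rescaling by $1/\e$, the first averaging measure lives on a graph of $C^1$-norm $O(\e)$ over $T_z$. The density of its projection differs from that of the second measure by $O(\e)$. So the three logarithmic energies in the variance agree up to $O(\e)$.

The increments of both rescaled fields have variance at most $C|x-y|$. Hence their difference tends to $0$ in probability, uniformly on $4B_s$. The deterministic factor in the length element of $D^\e$ is
\[
\mathsf a^{-1}\e^{\xi Q-1}e^{(1-\xi Q)\varphi}(1+o(1))=\mathsf a^{-1}(\e')^{\xi Q-1}(1+o(1)).
\]
So on $4B_s$ the lengths for $D^\e$ and for normalized flat LFPP on $T_z$ agree up to a factor $1+o(1)$. The ratio $K\e/\e'$ is large, so Theorem~\ref{thm:flat} and scaling finish the proof.
\end{proof}

\begin{prop}\label{prop:induct}
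There are $r_*,\tau,\tau_1>0$ with the following property. For $\delta\in(0,1/2)$, put
\[
\lambda_r=(1+\delta)\prod_{n\ge0}\big(1+r^{\tau_1(3/2)^n}\big).
\]
Then $\lambda_r\le2$ for $r\le r_*$. For all $\e$ small depending on $\delta$, and every site $s=(z,r)$:
\begin{itemize}
\item[\textup{(R)}] If $\e^{1-\zeta}\le r\le r_*$, then $\PP[\mathcal R(s,\lambda_r)]\ge1-r^{2d}$.
\item[\textup{(S)}] If $\e^{0.9}\le r\le r_*$, then with probability at least $1-r^\tau$,
\[
\widehat D^\e\le\lambda_r\widehat D_z+r^\tau w(s)\qquad\text{and}\qquad\widehat D_z\le\lambda_r\widehat D^\e+r^\tau w(s).
\]
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: (R) at all radii up to $r$ implies (S) at $r$.} Take a geodesic from $x$ to $\{y\}\cup\partial(3B_s)$ for one of the two metrics, and reroute it using $\mathcal R(s,\lambda_r)$. Two gaps of size at most $\rho=r^{1+\zeta/3}$ remain. We bound them by Lemma~\ref{lem:ends} for $D^\e$, and by Lemma~\ref{lem:mod}(ii) for $D_z$. The errors divided by $w(s)$, and the failure probabilities, are at most $Cr^c$. This defines $\tau$, independently of $\delta$ and $\tau_1$.

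\step{Step 2: (R) for $r\le\e^{0.6}$.} We apply Corollary~\ref{cor:compare} to $(D_z,D^\e)$ with $r_0=K\e$. The sites $s'$ that occur have $\iota(z,s')\le C\e^{0.2}$. So $D_z$ satisfies (H1) by Lemma~\ref{lem:mod}(ii). Choose $\ell\ge\ell_*$ with $e^{-c\ell}\le\delta/3$. By Lemmas~\ref{lem:start}, \ref{lem:planes} and \ref{lem:mod}(ii) and by \eqref{eq:criterion}, for large $K$ and small $\e$, each site of radius $r_0$ is $(1+\delta/3)$-good with probability at least $1-e^{-a\ell}$. This event is local when $K$ is large.

Since $r_0/r\le Kr^\zeta$, the displacement is at most $r^{1+\zeta/3}$ for small $\e$. By the choice of $a$, the failure probability is at most $r^{2d}$.

\step{Step 3: (R) for $r>\e^{0.6}$, given (S) at $r_0=r^{3/2}$.} Note that $r_0>\e^{0.9}$. A site $s'=(z',r_0)$ centered in $B_{7r}(z)$ has $\iota(z,s')\le Cr^{1/2}$. At $s'$, the statement (S) compares $D^\e$ with $D_{z'}$, and Lemma~\ref{lem:planes} compares $D_{z'}$ with $D_z$. The additive errors are at most $r^cw(s')$. By Lemma~\ref{lem:mod}(ii), the $D_z$-distance from $B_{s'}$ to $\partial(3B_{s'})$ is at least $r^{c/2}w(s')$, except with polynomially small probability.

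By \eqref{eq:criterion}, there is $c_1>0$ such that $s'$ is $\lambda_{r_0}(1+r^{c_1})$-good for $(D_z,D^\e)$ with probability at least $1-r^{c_1}$. Apply Corollary~\ref{cor:compare} with $\ell=(c_1/a)\log(1/r)$. If $\tau_1$ and $r_*$ are small, the resulting constant is at most $\lambda_{r_0}(1+r^{\tau_1})=\lambda_r$. The displacement is at most $Cr^{5/4}$, and the failure probability is at most $r^{2d}$. None of these constants depends on $\delta$.

The proposition follows by induction over the ranges $r\le\e^{0.6(2/3)^n}$, $n\ge0$.
\end{proof}

\begin{lemma}\label{lem:shell}
For small $\e$ and $\rho\in[100\e^{0.9},r_*]$, the shell ratio of $D^\e$ satisfies $\PP[Y(z,\rho)>t]\le Ce^{-ct}+C\rho^c$.
\end{lemma}

\begin{proof}
Cover $\partial B_\rho(z)$ and $\partial B_{3\rho/4}(z)$ by boundedly many sites $s$ of radius $\rho/100$. Let $u\in[2,\rho^{-c}]$. Except with probability $Cu^{-\theta}+C\rho^\tau$, each of them satisfies (S), has tangent modulus at most $u$, and has $u^{-1}\le w(s)/w(z,\rho)\le u$.

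On this event, the $D^\e$-distance across $A_{\rho/2,\rho}(z)$ is at least $cu^{-2}w(z,\rho)$. Also, two points of $\partial B_\rho(z)$ at distance at most $cu^{-C}\rho$ are joined inside some $3B_s$ by a path of length at most $w(s)$. Chaining along the sphere gives $Y\le C\log u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}

\textbf{Step 1: Convergence.} Let $D^\e$ and $\widetilde D^{\e'}$ be two approximations of the form \eqref{eq:De}, possibly with different $\varphi$ and $\mathsf K$. By (R) and Lemma~\ref{lem:ends} with $r$ the diameter of $M$, both are asymptotically equicontinuous in probability, and have tight diameters.

Fix $\delta$ and a small $r_0$, and let $\e,\e'$ be small. By (S), both metrics are close to the same tangent metric at each site of radius $r_0$. By \eqref{eq:criterion}, each such site is $((1+\delta)^2+r_0^c)$-good for $(D^\e,\widetilde D^{\e'})$ with probability at least $1-r_0^c$. By Lemma~\ref{lem:shell}, $D^\e$ satisfies (H1) at the radii in $[r_0,C\sqrt{r_0}]$.

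Apply Corollary~\ref{cor:compare} on all of $M$, and use equicontinuity at the endpoints. Letting $\e,\e'\to0$, then $r_0\to0$, and then $\delta\to0$, we find that $\sup|D^\e-\widetilde D^{\e'}|\to0$ in probability. So all the approximations \eqref{eq:De} converge to a single limit $D$.

\step{Step 2: Properties of the limit.} Passing to the limit in Lemma~\ref{lem:ends} and using the Borel--Cantelli lemma gives $D(x,y)\le|x-y|^c$ for all nearby $x,y$. By (R) and Lemma~\ref{lem:mod}(ii), for each site $s$ of small radius $r$ we have $D(B_s,\partial(2B_s))\ge r^C$ with probability at least $1-Cr^{2d}$. A union bound over $\mathcal S_r$, for dyadic $r$, gives the matching lower bound. Thus almost surely, for all sufficiently close $x,y$,
\begin{equation}\label{eq:holder}
|x-y|^{C}\le D(x,y)\le|x-y|^{c},
\end{equation}
with deterministic exponents, and $D$ vanishes only on the diagonal. A uniform limit of length metrics on a compact space is a length metric.

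The distance from $x$ to $\{y\}\cup\partial B$, for a ball $B\ni x$, is a limit of functionals of the field in any neighborhood of $\overline B$. These distances determine the lengths of paths in $B$. This gives locality. Letting $\e\to0$ and then $\delta\to0$ in (S), and decreasing $\tau$, we also get
\begin{equation}\label{eq:tangent}
\PP\big[\|\widehat D-\widehat D_z\|_s>r^\tau w(s)\big]\le Cr^\tau\qquad\text{for }s=(z,r).
\end{equation}

\step{Step 3: General fields.} By Lemma~\ref{lem:couple} we may assume that $h=H|_M+f$ with $f$ continuous. LFPP for $h$ is obtained from LFPP for $H|_M$ by the weight $e^{\xi f_\e}$, and $f_\e\to f$ uniformly. If length metrics $D_n$ converge uniformly to a metric $D$ inducing the topology, and $f_n\to f$ uniformly, then $e^{\xi f_n}\cdot D_n\to e^{\xi f}\cdot D$. This follows by cutting near-geodesics into boundedly many pieces on which $f$ is almost constant; see \cite[Lemma 2.12]{DFGPS}.

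So LFPP for $h$ converges in probability to $D^g_h=e^{\xi f}\cdot D$. To obtain one measurable map $h\mapsto D_h^g$, take the limit along a deterministic sequence of $\e$ for which the convergence for $H|_M$ is almost sure. Assertions 1 and 2 follow. Assertion 3 and the independence of $\mathsf K$ hold because the limit in Step 1 does not depend on $\varphi$ or $\mathsf K$. \qed

\section{Isometries are conformal: proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

We first prove two almost sure properties of a single space $(M,D)$, where $D=D^g_h$. One holds at every point and the other at almost every point. We then apply them on both sides of an isometry.

\subsection{Metric balls are often round}

Let $\mathcal B(x,t)$ be the open $D$-ball of radius $e^t$ about $x$. Say that $t$ is \textit{$K$-round at $x$} if there is a ball $B_\rho(z)\ni x$ with
\[
\partial B_\rho(z)\subset\mathcal B(x,t)\subset B_{K\rho}(z),\qquad\rho\le e^{t/K}.
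\]

\begin{lemma}\label{lem:round}
There is a deterministic $c_2>0$ such that, for each $c_3\in(0,c_2]$, the following holds almost surely. There is $K<\infty$ such that, for all large $n$ and all $x\in M$, the levels $t\in[-2c_3n,-c_3n]$ that are not $K$-round at $x$ have Lebesgue measure at most $c_3n/3$.
\end{lemma}

\begin{proof}
Adding a continuous function to the field changes $\log D$ and the shell ratios by bounded amounts. So it suffices to prove \eqref{eq:sumY} below for $h=H|_M$.

The proof of Lemma~\ref{lem:shell}, with \eqref{eq:tangent} in place of (S), gives $\PP[Y(z,e^{-k})>t]\le Ce^{-ct}+Ce^{-ck}$ for $k\geq k_1$. By \eqref{eq:holder} and chaining, there is a deterministic $C_1$ such that almost surely $Y(z,e^{-k})\le C_1k$ for all $z$ and all large $k$. The truncated variables $\min(Y(z,e^{-k}),C_1k)$ therefore have a uniformly bounded exponential moment.

By locality, $Y(z,e^{-k})$ is measurable for its ambient shell. Split the indices $k$ into boundedly many residue classes, and apply H\"older's inequality and \eqref{eq:decouple}. The exponential Markov inequality and a union bound then show that almost surely, for all large $n$,
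\begin{equation}\label{eq:sumY}
\sum_{k=k_1}^nY(z,e^{-k})\le Cn\qquad\text{for all centers $z$ of sites in }\mathcal S_{e^{-n}/10}.
\end{equation}

Given $x$, choose such a center $z$ within $e^{-n}/10$ of $x$. Let $u_k$ and $\bar u_k$ be the minimum and maximum of $\log D(x,\cdot)$ on $\partial B_{e^{-k}}(z)$. Since $x\in B_{e^{-k}/2}(z)$, we have $\bar u_k-u_k\le Y(z,e^{-k})$. Hence $N(t)=\#\{k\in[k_1,n]:u_k\le t\le\bar u_k\}$ has integral at most $Cn$. So $N(t)\le K_0:=\lceil3C/c_3\rceil$ outside a set of measure $c_3n/3$.

Let $t\in[-2c_3n,-c_3n]$ satisfy $N(t)\le K_0$, and let $k_0\ge k_1$ be the first index with $u_{k_0}\le t$. By \eqref{eq:holder}, if $c_2$ is small then $c|t|\le k_0\le n/2$. The ball $\mathcal B(x,t)$ is connected and misses $\partial B_{e^{1-k_0}}(z)$, so it lies in $B_{e^{1-k_0}}(z)$. The sequence $u_k$ is decreasing. So some $k\in[k_0,k_0+K_0]$ has $\bar u_k<t$, which means $\partial B_{e^{-k}}(z)\subset\mathcal B(x,t)$. This proves the lemma.
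\end{proof}

\subsection{Averages over scales at a typical point}

Let $h_r(x)$ be the mollification of $h$ with respect to $g$. For a function $F$ of $r$, write
\[
\langle F\rangle_T:=\frac1T\int_{T_0}^TF(e^{-t})\,dt,
\]
where $T_0$ is a large fixed number.

\begin{lemma}\label{lem:ergodic}
There is a constant $\mathsf c$, independent of $(M,g)$ and $h$, such that the following holds almost surely for almost every $x\in M$. If a path $P$ with $P(0)=x$ is differentiable at $0$, with $P'(0)=u\ne0$, then
\[
\lim_{T\to\infty}\big\langle\xi^{-1}\log D(x,P(r))-h_r(x)-Q\log r\big\rangle_T=Q\log|u|+\mathsf c .
\]
Here we assume that $P(r)\neq x$ for $r>0$.
\end{lemma}

\begin{proof}
By Fubini's theorem we may fix $x$. Adding a continuous $f$ to the field changes both $\xi^{-1}\log D(x,P(r))$ and $h_r(x)$ by $f(x)+o(1)$. So we may assume $h=H|_M$.

We claim that almost surely $D(x,y)/D_x(x,y)\to1$ as $y\to x$. By the Borel--Cantelli lemma, for large $n$ the site $s=(x,e^{-n})$ satisfies $\|\widehat D-\widehat D_x\|_s\le e^{-\tau n}w(s)$, and its tangent modulus is $e^{o(n)}$. Choose $n$ with $e^{-n}\asymp|x-y|^{1-\kappa}$, for a small $\kappa>0$. By \eqref{eq:mod}, $D_x(x,y)$ is then much smaller than $D_x(x,\partial(3B_s))$ and much larger than $e^{-\tau n}w(s)$. This proves the claim.

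By \eqref{eq:moll} with $\varphi=0$, we may also replace $h_r(x)$ by the flat mollification $h^x_r(x)$ on $T_x$. It remains to treat
\[
\Gamma_r(v):=\xi^{-1}\log D_{T_x}(x,x+rv)-h^x_r(x)-Q\log r,
\]
for nonzero tangent vectors $v$. By Theorem~\ref{thm:flat}, the process $(\Gamma_{e^{-t}})_{t\in\R}$ is a function of the scaling flow of the field about $x$, modulo constants. This flow is stationary, and it is mixing by Lemma~\ref{lem:decouple}.

By Lemma~\ref{lem:mod}(ii), $\Gamma_1$ is continuous, with integrable supremum on compact sets avoiding $0$. Scale and rotation covariance give $\E\Gamma_1(v)=Q\log|v|+\mathsf c$. Apply Birkhoff's theorem to $\Gamma_r(v)$ for $v$ in a countable dense set, and to the oscillations of $\Gamma_r$ on countably many small balls. The mean oscillation tends to $0$ with the radius of the ball. Since $\pi_xP(r)=x+r(u+o(1))$, the lemma follows.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:rigid} and Corollary~\ref{cor:determine}}

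We use the following criterion \cite[Theorem 1.2]{Nta}. The \textit{eccentricity} of a bounded open set $O\subset\R^d$ is the infimum of the numbers $K$ such that $B\subset O\subset KB$ for some Euclidean ball $B$. Let $F$ be an orientation-preserving embedding of an open subset of $\R^d$ into $\R^d$. Suppose there is $K<\infty$ such that every point lies in open sets $O$ of arbitrarily small diameter for which $O$ and $F(O)$ both have eccentricity at most $K$. Then $F$ is quasiconformal.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Primes refer to the second space. We work on the event where Lemmas~\ref{lem:round} and \ref{lem:ergodic} hold for both spaces, with the same $c_3$ and $K$. Let $\Phi$ be as in the statement. It is a homeomorphism between open subsets of the two manifolds.

\step{Step 1: $\Phi$ is locally quasiconformal.} Let $x\in U$. For each large $n$, some $t\in[-2c_3n,-c_3n]$ is $K$-round both at $x$ and at $\Phi(x)$. Let $B$ and $B'$ be the corresponding balls, and put
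\[
O=\mathcal B(x,t)\cup B\cup\Phi^{-1}(B').
\]
The set $\Phi^{-1}(B')$ is open and small, and its boundary lies in $\mathcal B(x,t)\subset KB$. Since $M\setminus KB$ is connected, $\Phi^{-1}(B')\subset KB$. Thus $B\subset O\subset KB$, and in the same way $B'\subset\Phi(O)\subset KB'$.

In charts, after composing with a reflection if necessary, the criterion shows that $\Phi$ is locally quasiconformal. Hence $\Phi\in W^{1,d}_{\rm loc}$, it is differentiable almost everywhere with invertible differential, and both $\Phi$ and $\Phi^{-1}$ preserve null sets \cite[Sections 32--33]{Vai}.

\step{Step 2: $\Phi$ is conformal.} For almost every $x\in U$, the map $\Phi$ is differentiable at $x$ with invertible differential, and Lemma~\ref{lem:ergodic} holds both at $x$ and at $\Phi(x)$. Apply it to a short smooth arc $P$ with $P'(0)=u$, and to $\Phi\circ P$. The two distances are equal. Subtracting gives
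\begin{equation}\label{eq:diff}
\lim_{T\to\infty}\big\langle h_r(x)-h'_r(\Phi(x))\big\rangle_T=Q\log\frac{|d\Phi_x(u)|}{|u|}.
\end{equation}
The left side does not depend on $u$. So $d\Phi_x$ is conformal almost everywhere, and $\Phi$ is $1$-quasiconformal. Such a homeomorphism between smooth Riemannian manifolds is a smooth conformal diffeomorphism. For $d\ge3$ this is a theorem of Lelong-Ferrand; see \cite{LS}. For $d=2$ it is Weyl's lemma in isothermal coordinates.

\step{Step 3: The fields agree.} Let $\Delta_T(x)$ be the average on the left of \eqref{eq:diff}. As $T\to\infty$, it converges to $h-h'\circ\Phi$ as a generalized function on $U$, and to $Q\log|d\Phi|$ almost everywhere. To identify the two limits, it suffices to bound $\Delta_T$ in $L^2_{\rm loc}(U)$ along a subsequence. Put
\[
Z_r(x)=\xi^{-1}\log D(x,\partial B_r(x))-h_r(x)-Q\log r,\qquad I_r(x)=h_{er}(x)-h_r(x).
\]
Up to bounded errors, we may compute these with the field $H|_M$. Then $I_r(x)$ has bounded variance. By \eqref{eq:tangent} and Lemma~\ref{lem:mod}(ii), we have $\PP[|Z_r(x)|>t]\le Ce^{-ct}+Cr^c$. By \eqref{eq:holder} and a Gaussian union bound, almost surely $\sup_x|Z_r(x)|\le C\log(1/r)$ for small $r$, with $C$ deterministic. The variables truncated at this level have bounded second moments. By Fatou's lemma, almost surely, in any coupling of the two fields,
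\begin{equation}\label{eq:fatou}
\liminf_{T\to\infty}\big\langle\|Z_r\|_{L^2}^2+\|Z'_r\|_{L^2}^2+\|I'_r\|_{L^2}^2\big\rangle_T<\infty .
\end{equation}
This event does not involve $\Phi$.

On a compact subset of $U$, there is an integer $j$ such that $B_{e^{-j}r}(\Phi(x))\subset\Phi(B_r(x))\subset B_{e^jr}(\Phi(x))$ for small $r$. Comparing the distances to the three boundaries gives
\[
|h_r(x)-h'_r(\Phi(x))|\le|Z_r(x)|+\sum_{|i|\le j}\big(|Z'_{e^ir}(\Phi(x))|+|I'_{e^ir}(\Phi(x))|\big)+Qj .
\]
Since $\Phi$ is smooth, \eqref{eq:fatou} gives the required $L^2$ bound. Hence $h=h'\circ\Phi+Q\log|d\Phi|$ on $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:determine}]
The isometry class is a random element of the Gromov--Hausdorff space, which is Polish. For the first assertion, apply Theorem~\ref{thm:rigid} to two fields sampled conditionally independently given this class. For the second, suppose that the two laws are not mutually singular. Then the fields can be coupled so that the spaces are isometric with positive probability. By Theorem~\ref{thm:rigid}, the manifolds are conformally diffeomorphic.
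\end{proof}

\end{document}
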